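\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{set}[thm]{Settings}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ol}{\overline}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Sq}{Sq}
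\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Calabi--Yau 3-folds connected to the quintic]
{On the topology and Hodge structures of Calabi--Yau 3-folds
connected to the quintic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reid's fantasy predicts that Calabi--Yau 3-folds, K\"ahler or not, are connected by conifold transitions.
We show that every closed simply connected spin $6$-manifold, after connected sum with any sufficiently large number of copies of $S^3\times S^3$, is reached from the quintic 3-fold by deformations and conifold transitions.
The resulting 3-folds satisfy the $\partial\bar\partial$-lemma and the Hodge--Riemann relations on $H^3$.

The main step is to connect unbounded families of non-projective Tyurin smoothings to the quintic.
These include the Hashimoto--Sano 3-folds with arbitrarily large $b_2$, on which we also find Hodge--Riemann line bundles.
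\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a \emph{Calabi--Yau 3-fold} we mean a simply connected compact complex 3-fold $X$ with $\omega_X\simeq\cO_X$ and $H^i(X,\cO_X)=H^0(X,\Omega^i_X)=0$ for $i=1,2$.
A \emph{conifold transition} contracts disjoint $(-1,-1)$-curves to nodes and then smooths the nodes.
We say that $X$ and $X'$ are \emph{connected}, and write $X\sim X'$, if one is obtained from the other by finitely many deformations, conifold transitions and their inverses.
Reid \cite{Re} proposed that Calabi--Yau 3-folds form a single web under such operations once non-K\"ahler 3-folds are admitted.

The web of the quintic contains all Calabi--Yau complete intersections in products of projective spaces (\cite{GH}, \cite{Wan}).
It also contains the Clemens manifolds, which are connected sums of copies of $S^3\times S^3$ (\cite{Fr91}, \cite{LT}).
General ones satisfy the $\partial\bar\partial$-lemma and have a polarized Hodge structure on $H^3$ (\cite{Fr19}, \cite{Li}).
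Thus $b_3$ is unbounded in this web.
Contracting curves and smoothing never increases $b_2$, however, and it only restricts the cubic form to a sublattice.

Calabi--Yau 3-folds $X(a)$ with $b_2=a+3$ arbitrarily large were obtained by Hashimoto and Sano \cite{HS} in a different way, by smoothing non-projective SNC varieties.
(The earlier examples of Fine and Panov \cite{FP} with large $b_2$ carry holomorphic $2$-forms.)
Sano \cite{Sa} proved the $\partial\bar\partial$-lemma and the Hodge--Riemann relations on $H^3$ for $X(a)$; see also \cite{Ch}.
The purpose of this paper is to show that such smoothings belong to the web of the quintic, and to determine the topological types in this web up to the value of $b_3$.

\begin{thm}\label{thm:main}
Let $M$ be a closed simply connected spin $6$-manifold.
For every sufficiently large $k$, there is a Calabi--Yau 3-fold $X$ with the following properties.
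\begin{enumerate}
\item[(i)] $X$ is connected to the quintic 3-fold.
\item[(ii)] $X$ is orientation-preservingly diffeomorphic to $M\# k(S^3\times S^3)$.
\item[(iii)] $X$ satisfies the $\partial\bar\partial$-lemma, and the cup product polarizes the Hodge structure on $H^3(X)$.
\end{enumerate}
\end{thm}

Hence being connected to the quintic puts no restriction on $b_2$, the torsion, the cubic form or $p_1$, beyond those which hold for all simply connected spin $6$-manifolds.
Assertion (i) comes from a connectedness theorem for the following smoothings.

\begin{set}\label{set:intro}
Let $Y_1,Y_2$ be smooth projective rational 3-folds, and let $D$ be a K3 surface embedded in each of them as an anticanonical divisor.
Put $N_i:=-K_{Y_i}|_D$.
Let $C_1,\ldots,C_r\subset D$ ($r\ge1$) be smooth connected curves with $\sum C_i\in|N_1+N_2|$.
Let $X_1$ be obtained from $Y_1$ by blowing up $C_1,\ldots,C_r$ in this order, where $D$ is identified with its strict transform at each stage.

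The SNC variety $X_0:=X_1\cup_DY_2$ is $d$-semistable and has trivial dualizing sheaf.
It need not be projective, but it has a semistable smoothing $\cX\to\Delta$ (\cite[Theorem 4.2]{KN}, \cite[Theorem 2.6, Remark 2.7]{HS}).
We write $X(Y_1,Y_2;C_1,\ldots,C_r)$ for the fiber over a small $t\neq0$.
\end{set}

\begin{thm}\label{thm:web}
In Settings \ref{set:intro}, assume that $\sum C_i$ is reduced with only nodes, and that one of the following holds.
\begin{enumerate}
\item[(a)] $Y_1=Y_2=\bP^3$, and the two embeddings of $D$ are arbitrary.
\item[(b)] $Y_1=Y_2=(\bP^1)^3$, the surface $D$ is general, and its two embeddings differ by a product of covering involutions of the three projections $D\to\bP^1\times\bP^1$.
\end{enumerate}
Then $X(Y_1,Y_2;C_1,\ldots,C_r)$ is connected to the quintic 3-fold.
\end{thm}

Sano asked for a non-K\"ahler Calabi--Yau manifold with a \emph{Hodge--Riemann line bundle}, that is, one whose first Chern class satisfies the hard Lefschetz theorem and the Hodge--Riemann relations in every degree \cite[Definition 4.1, Example 4.6]{Sa}.
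The 3-folds $X(a)$ themselves answer this question.

\begin{cor}\label{cor:HS}
For every $a\ge1$, the Hashimoto--Sano 3-fold $X(a)$ is connected to the quintic and carries a Hodge--Riemann line bundle.
\end{cor}

To prove Theorem \ref{thm:web}, we convert a birational link of the pair $(Y_1,D)$ into two conifold transitions, and use such links to undo the gluing.
To prove Theorem \ref{thm:main}, we take a highly twisted gluing, so that there are many curves $C_i$.
Lines meeting these curves four times then impose any prescribed linear relations on $H^2$.

Twisting the gluing to increase the number of centers is the idea of \cite{HS}.
Successive blow-ups of curves on an anticanonical K3 surface appear in \cite{Lee} and \cite{CHNP}.
The cubo-cubic Cremona transformation was applied to quartic surfaces in \cite{Og}.
A related way to obtain $(-1,-1)$-curves, by blowing up points on a boundary divisor, is used in \cite{Ag}.

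Section 2 collects the deformation theory and the topology that we need.
Section 3 contains the proofs of Theorems \ref{thm:web} and \ref{thm:main}.
Hodge--Riemann line bundles and Corollary \ref{cor:HS} are treated in Section 4.

\begin{rem}
We do not claim that every Calabi--Yau 3-fold is connected to the quintic.
Our chains pass through non-K\"ahler 3-folds, so they have no bearing on the boundedness of projective ones.
\end{rem}

\section{Preliminaries}

Let $X=X(Y_1,Y_2;C_1,\ldots,C_r)$ and $\Lambda^p:=\Omega^p_{\cX/\Delta}(\log X_0)|_{X_0}$.
Let
\[
\rho\colon H^2(X_1,\bZ)\oplus H^2(Y_2,\bZ)\to H^2(D,\bZ)
\]
be the difference of the restriction maps, so that $\Pic X_0=\Ker\rho$.
The next lemma is standard (cf.\ \cite[Section 3]{HS}).

\begin{lem}\label{lem:top}
\begin{enumerate}
\item[(i)] $X$ is a Calabi--Yau 3-fold, and
\[
\Pic X=H^2(X,\bZ)=\Ker\rho/\bZ(D,-D).
\]
\item[(ii)] We have $b_3(X)=2\rk\Coker\rho+b_3(X_1)+b_3(Y_2)$.
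If $\Image\rho$ is primitive, then $H_2(X,\bZ)$ is torsion free.
\item[(iii)] For $L=(L_1,L_2)\in\Ker\rho$, we have $L^3=L_1^3+L_2^3$ and
\[
\chi(X,L)=\chi(X_1,L_1)+\chi(Y_2,L_2)-\chi(D,L_2|_D).
\]
\item[(iv)] $H^0(X_0,\Lambda^1)=H^0(X_0,\Lambda^2)=0$, and $H^1(X_0,\Lambda^1)$ is spanned by Chern classes of line bundles.
\end{enumerate}
\end{lem}

\begin{proof}
The manifold $X$ is glued from $X_1\setminus D$ and $Y_2\setminus D$, whose fundamental groups are normally generated by a meridian of $D$.
A fiber of the last exceptional divisor meets $D$ transversally in one point, so it kills the meridian.
Hence $\pi_1(X)=1$.

The Clemens contraction $X\to X_0$ has circle fibers over $D$ and is bijective elsewhere.
Its Leray spectral sequence gives the description of $H^2(X,\bZ)$ and an exact sequence
\[
0\to H^3(X_0,\bZ)\to H^3(X,\bZ)\to H^2(D,\bZ).
\]
The group $H^3(X_0,\bZ)$ is an extension of the free group $H^3(X_1,\bZ)\oplus H^3(Y_2,\bZ)$ by $\Coker\rho$.
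This proves the assertion on torsion.

The weight spectral sequence gives $b_3(X)$ and shows that the limiting mixed Hodge structure on $H^2$ is of type $(1,1)$.
The Hodge spectral sequences of $\Lambda^\bullet$ and of $X$ degenerate at $E_1$ and have the same Hodge numbers (see \cite[Theorem 2.4, Proposition 2.8]{Sa}).
This gives (iv) and the rest of (i).
Finally, (iii) follows from flatness.
\end{proof}

We use the following case of \cite[Theorem 1.6, Remark 3.4]{Sa}.

\begin{thm}[Sano]\label{thm:sano}
Let $Z$ be a proper SNC 3-fold without triple intersection, whose components $Z_i$ are projective with $H^1(Z_i,\cO_{Z_i})=0$.
Suppose that its double locus has $s$ connected components, and that the restrictions of real $(1,1)$-classes from the $Z_i$ span a space containing a positive definite subspace of dimension $s$.
Then $H^3$ of a nearby fiber of a semistable smoothing of $Z$ is a pure Hodge structure polarized by the cup product.
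\end{thm}

We need to smooth the double locus and nodes simultaneously.
Let $\cM$ be the line bundle on $X_0$ which is $\cO(-D)$ on $X_1$ and $\cO(D)$ on $Y_2$.
Let $s_1\in H^0(\cM)$ vanish on $X_1$ and cut out $D$ on $Y_2$.
Define $s_2\in H^0(\cM^{-1})$ symmetrically.

Let $\ell_1,\ldots,\ell_m\subset X_0\setminus D$ ($m\ge0$) be disjoint $(-1,-1)$-curves, and let $\pi\colon X_0\to\ol X_0$ be their contraction.
The quadruple $(\ol X_0,\cM,s_1,s_2)$ has a versal deformation over an analytic germ $S$.
Indeed, $\cM$ extends uniquely to the Kuranishi family of $\ol X_0$ because $H^1(\cO)=H^2(\cO)=0$, and pairs of sections are parametrized by a linear space over its base.
The product $t:=s_1s_2$ is a function on $S$, and along $D$ the family is locally $\{z_1z_2=t\}\subset\bC^4\times S$.
At the $j$-th node it has the form $z_1^2+\cdots+z_4^2=\epsilon_j$ with $\epsilon_j\in\cO_S$.

The curves $\ell_j$ extend uniquely along $\cX\to\Delta$ and can be contracted simultaneously (cf.\ \cite{Fr86}).
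Together with $\cO_{\cX}(X_1)$, and after rescaling the parameter, this gives an arc
\begin{equation}\label{eq:arc}
\sigma\colon\Delta\to S,\qquad t(\sigma(\tau))=\tau,\qquad \epsilon_j(\sigma(\tau))=0.
\end{equation}

The proof below adapts the $T^1$-lifting arguments of \cite{KN} and \cite{Na}.
Part (ii) is a version of Friedman's criterion \cite{Fr86}.

\begin{prop}\label{prop:smooth}
\begin{enumerate}
\item[(i)] $S$ is smooth and $t\colon S\to\bC$ is a submersion.
\item[(ii)] Suppose that $\ell_j$, as a linear form on $\Pic X_0\otimes\bC$, lies in the span of the other curves.
Then $d\epsilon_j$ is non-zero on the tangent space of $\{t=0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Omega$ be the sheaf on $\ol X_0$ which equals $\Lambda^1$ away from the nodes and the sheaf of K\"ahler differentials away from $D$.
It has depth $2$ at the nodes, so $\Omega=\pi_*\Lambda^1$.
The sheaf $R^1\pi_*\Lambda^1$ has stalk $H^1(\ell_j,\Omega^1_{\ell_j})=\bC$ at the $j$-th node.
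We obtain an exact sequence
\begin{equation}\label{eq:leray}
0\to H^1(\Omega)\to H^1(\Lambda^1)\xrightarrow{\deg}\bC^m\to H^2(\Omega)\to H^2(\Lambda^1)\to0.
\end{equation}
Line bundles of degree zero on all $\ell_j$ descend to $\ol X_0$.
Thus $H^1(\Omega)$ is spanned by Chern classes, by Lemma \ref{lem:top}(iv).
The same lemma gives $H^0(\Omega)=0$ and $H^3(\Omega)^*=\Hom(\Omega,\cO)=H^0(\Lambda^2)=0$.

\noindent(i)
Let $X_A$ be a deformation of the quadruple over an Artinian local $\bC[[t]]$-algebra $A$, with $s_1s_2=t$.
The relative version $\Omega_A$ of $\Omega$ is flat over $A$.
Line bundles extend to $X_A$, so $H^1(\Omega_A)\to H^1(\Omega)$ is onto.
Hence $R\Gamma(\Omega_A)$ is a complex of free modules in degrees $1,2$ with zero differential.
Also $\omega_{X_A/A}$ is trivial, since $H^1(\ol X_0,\cO)=0$.

The local model along $D$ is unique, and the other singularities are hypersurface singularities.
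So, for a finite $A$-module $I$, the extensions of the quadruple over $A\oplus I$ with the same $t$ are classified by
\[
\Ext^1(\Omega_A,\cO_{X_A}\otimes_AI)\simeq\Hom_A(H^2(\Omega_A),I),
\]
where the isomorphism is given by duality.
There are no infinitesimal automorphisms, because $\Hom(\Omega,\cO)=0$.
Therefore the deformation functor is pro-represented by a $\bC[[t]]$-algebra $R$, and $\Der_{\bC[[t]]}(R,-)$ is exact on modules of finite length.

Write $R=\bC[[t,w_1,\ldots,w_h]]/J$ with $h$ minimal.
By exactness, all derivations $R\to\bC$ over $\bC[[t]]$ lift to derivations of $R$.
Thus $J$ is stable under every $\partial/\partial w_i$, and so it is generated by $J\cap\bC[[t]]$.
The arc \eqref{eq:arc} shows that $J=0$.
Since $\widehat{\cO}_S$ is smooth over $R$, we obtain (i).

\noindent(ii)
By \eqref{eq:leray}, the first order deformations with $t=0$ form a space of dimension $h^2(\Lambda^1)+m-\rk(\deg)$.
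Those with $d\epsilon_j=0$ are trivial near the $j$-th node.
They are therefore contractions of first order deformations of the variety in which $\ell_j$ is left uncontracted.
For that variety $m$ is smaller by one and $\rk(\deg)$ is unchanged.
Hence they form a proper subspace.
\end{proof}

\begin{cor}\label{cor:def}
\begin{enumerate}
\item[(i)] The deformation class of $X$ does not depend on the smoothing.
It is constant in connected families of the data in Settings \ref{set:intro}.
\item[(ii)] If the family over the germ $S$ has smooth fibers, then they are deformation equivalent to each other and to a conifold transition of $X$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $S$ to be a ball.
The locus of smooth fibers is the complement of an analytic subset, so it is connected and dense if it is non-empty.
With the arc \eqref{eq:arc}, this proves (ii).
For $m=0$, every semistable smoothing of $X_0$ is induced from $S$.
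Nearby data give points of $\{t=0\}$, and arcs transverse to $\{t=0\}$ at these points give semistable smoothings.
This proves (i).
\end{proof}

If $N_1+N_2$ is very ample, we write $X(Y_1,Y_2)$ for the deformation class of $X(Y_1,Y_2;C)$ with $C\in|N_1+N_2|$ smooth.
It depends on the two embeddings of $D$.

\begin{lem}\label{lem:merge}
If $N_1+N_2$ is very ample and $C=\sum C_i$ is reduced with only nodes, then $X(Y_1,Y_2;C_1,\ldots,C_r)\sim X(Y_1,Y_2)$.
\end{lem}

\begin{proof}
Near a node of $C$, choose coordinates on $Y_1$ with $D=\{x=0\}$ and $C=\{x=zw=0\}$.
Then $\Bl_CY_1$ has one node $xv=zw$ over this point, and it lies off the strict transform of $D$.
Blowing up the branches $\{x=z=0\}$ and $\{x=w=0\}$ in turn gives a small resolution.
Thus $X_1\to\Bl_CY_1$ contracts disjoint $(-1,-1)$-curves in $X_1\setminus D$.

A general pencil containing $C$ deforms $\ol X_0=\Bl_CY_1\cup_DY_2$, together with $\cM,s_1,s_2$, to $\Bl_{C'}Y_1\cup_DY_2$ with $C'$ smooth.
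Since $t$ is a submersion, members of $X(Y_1,Y_2)$ occur over $S$.
Now apply Corollary \ref{cor:def}(ii).
\end{proof}

We turn to topology.
For a finitely generated abelian group $G$, put $\Omega_6(G):=\Omega_6^{\mathrm{Spin}}(K(G,2))$.
A closed simply connected spin $6$-manifold $M$ with a homomorphism $H_2(M)\to G$ has a class in $\Omega_6(G)$.
By surgery, every class arises from an $M$ for which this homomorphism is an isomorphism.
If $F$ is free abelian, a class in $\Omega_6(F)$ defines an odd polynomial
\[
\chi(\eta)=\int_M\Bigl(\frac{\eta^3}{6}-\frac{p_1(M)\,\eta}{24}\Bigr),\qquad\eta\in F^*=\Hom(F,\bZ).
\]
On a Calabi--Yau 3-fold, $\chi(\eta)$ is the Euler characteristic of the line bundle with class $\eta$.
We need two consequences of the classification of $6$-manifolds.

\begin{thm}\label{thm:class}
\begin{enumerate}
\item[(i)] \textup{(Wall \cite[Theorem 5]{Wal})}
The polynomial $\chi$ is integer valued, and it determines the class in $\Omega_6(F)$.
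\item[(ii)] \textup{(Kreck \cite[Theorem D]{Kr})}
Let $M,M'$ be closed simply connected spin $6$-manifolds with isomorphisms $H_2(M)\simeq G\simeq H_2(M')$.
If they have the same Euler number and the same class in $\Omega_6(G)$, then they are orientation-preservingly diffeomorphic.
\end{enumerate}
\end{thm}

The next lemma is needed only when $H_2(M)$ has torsion.

\begin{lem}\label{lem:bordism}
Let $F\to G$ be a surjection from a finitely generated free abelian group.
Then $\Omega_6(F)\to\Omega_6(G)$ is surjective.
\end{lem}

\begin{proof}
Write $K_F,K_G$ for the Eilenberg--MacLane spaces.
By \cite{EM}, we have $H_3(K_G)=0$, and $H_{2i}(K_G)$ is the $i$-th divided power of $G$ for $i\le3$.
So $H_{2i}(K_F)\to H_{2i}(K_G)$ is onto for $i\le3$.
In the Atiyah--Hirzebruch spectral sequence, the terms of total degree $6$ are
\begin{gather*}
E^2_{6,0}=H_6(-;\bZ),\qquad E^2_{5,1}=H_5(-;\bZ/2),\\
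E^2_{4,2}=H_4(-;\bZ/2),\qquad E^2_{2,4}=H_2(-;\bZ).
\end{gather*}
The differentials $d_2$ leaving the two lowest rows are dual to $\Sq^2$, after reduction modulo $2$ in the bottom row \cite{Te}.

We first show that $E^3_{5,1}=0$ for $K_G$.
In degrees at most $8$, the ring $H^*(K_G;\bZ/2)$ is polynomial on classes $x_i$, $y_j$, $\Sq^2y_j$ of degrees $2,3,5$, where the $y_j$ are reductions of integral classes.
Suppose that $u=\sum c_{ij}x_iy_j+\sum c_j\Sq^2y_j$ annihilates $d_2(E^2_{7,0})$.
Then $\Sq^2u$ vanishes on integral homology, so it is the reduction of an integral class.
Therefore
\[
0=\Sq^1\Sq^2u=\sum c_{ij}\bigl(x_iy_j^2+\Sq^1x_i\cdot\Sq^2y_j\bigr),
\]
and all $c_{ij}$ vanish.
Thus $u\in\Sq^2H^3(K_G;\bZ/2)$, as required.

Now take a class in $\Omega_6(G)$, and lift its image in $H_6(K_G)$ to $z\in H_6(K_F)$.
The element $d_2z$ is given by the alternating form $(a,b)\mapsto\langle a^2b+ab^2,z\rangle$ on $\Hom(F,\bZ/2)$, which vanishes on the subspace $\Hom(G,\bZ/2)$.
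So it is a sum of forms $f\wedge f'$ with $f\in\Ker(F\to G)$ and $f'\in F$.
The cycle $\bP^2\times\bP^1\to K_F$ defined by $(f,f')$ has differential $f\wedge f'$ and maps to zero in $H_6(K_G)$.
Hence we may assume that $d_2z=0$.

As $K_F$ has no odd homology, $z$ comes from $\Omega_6(F)$.
After subtracting this lift, our class lies in the filtration step of $E_{4,2}$.
For $K_F$, the terms $E^2_{4,2}$ and $E^2_{2,4}$ consist of permanent cycles and surject onto those for $K_G$.
This proves the lemma.
\end{proof}

\section{Proof of Theorems}

\subsection{Changing the gluing}

The following lemma turns birational links into conifold transitions.

\begin{lem}\label{lem:link}
Let $D$ be anticanonical in smooth projective rational 3-folds $Y_1,Y_1',Y_2$, with normal bundles $N_1,N_1',N_2$.
Let $\Gamma,\Gamma'\subset D$ be smooth connected curves.
Suppose that there is an isomorphism $\Bl_\Gamma Y_1\simeq\Bl_{\Gamma'}Y_1'$ which is the identity on $D$.
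If $N_1+N_2$, $N_1'+N_2$ and $N_1+N_2-\Gamma$ are very ample, then $X(Y_1,Y_2)\sim X(Y_1',Y_2)$.
\end{lem}

\begin{proof}
We have $N_1-\Gamma=N_1'-\Gamma'$ in $\Pic D$.
A general $R\in|N_1+N_2-\Gamma|$ is smooth and transverse to $\Gamma$ and to $\Gamma'$.
The data $(Y_1,Y_2;\Gamma,R)$ and $(Y_1',Y_2;\Gamma',R)$ define the same SNC variety.
Apply Lemma \ref{lem:merge} to both.
\end{proof}

\begin{lem}\label{lem:base}
Let $Y=\bP^3$ or $(\bP^1)^3$, and use the same embedding of $D$ on both sides.
Then $X(Y,Y)$ is connected to the quintic.
\end{lem}

\begin{proof}
Let $D=\{f=0\}$ and let $g\in H^0(-2K_Y)$ be general.
Consider the family of double covers $(w-f)(w+f)=tg$ of $Y$.
Blowing up the Weil divisor $\{t=w-f=0\}$ makes it semistable, with central fiber $\Bl_CY\cup_DY$ for $C=\{f=g=0\}$.
So $X(Y,Y)$ is the class of the double covers branched along smooth members of $|{-2K_Y}|$.

For general $a,b,c\in H^0(-K_Y)$, the double cover $w^2=b^2-4ac$ has only nodes.
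The hypersurface $\{au^2+buv+cv^2=0\}\subset\bP^1\times Y$ is a small resolution of it.
Any two Calabi--Yau complete intersection 3-folds in products of projective spaces are connected (\cite{GH}, \cite{Wan}), so this hypersurface is connected to the quintic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:web}(b)]
By Lemmas \ref{lem:merge} and \ref{lem:base}, it suffices to show that composing $D\hookrightarrow Y_1$ with one covering involution $\iota$ changes $X(Y_1,Y_2)$ to a class connected to it.
Write $Y_1=\bP^1\times Q$ with $Q=\bP^1\times\bP^1$, so that $\iota$ is the involution of $D\to Q$.
Then $D=\{au^2+buv+cv^2=0\}$ with $a,b,c\in H^0(Q,\cO(2,2))$ general.
Let $f_1,f_2,f_3\in\Pic D$ be the fiber classes of the three projections to $\bP^1$.

Let $W\to Q$ be the projective completion of the total space of $\cO(2,2)$, with fiber coordinate $w$.
The elementary transformation $w=au/v$ gives $\Bl_\Gamma Y_1\simeq\Bl_{\Gamma'}W$, where $\Gamma=\{v=a=0\}$ and $\Gamma'=\{w=a=0\}$.
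It maps $D$ isomorphically onto the anticanonical surface $\{w^2+bw+ac=0\}$, which contains $\Gamma'$.
The classes $N_1-\Gamma=f_1+2f_2+2f_3$ and $-K_W|_D=4f_2+4f_3$ are base point free, and $N_2$ is very ample.
So Lemma \ref{lem:link} gives $X(Y_1,Y_2)\sim X(W,Y_2)$.

The involution $\iota$ extends to the automorphism $w\mapsto-b-w$ of $W$.
Hence $X(W,Y_2)$ is unchanged when we compose the embedding with $\iota$.
Applying the link backwards finishes the proof.
\end{proof}

For (a) we use standard facts on K3 surfaces, for which we refer to \cite{Hu}.
A \emph{quartic class} on $D$ is a very ample class $h$ with $h^2=4$.
For two quartic classes, write $X(h_1,h_2)$ for the class $X(\bP^3,\bP^3)$ defined by the embeddings $|h_1|$ and $|h_2|$.

\begin{lem}\label{lem:cremona}
If $h,h',h_2$ are quartic classes on $D$ with $h\cdot h'=6$, then $X(h,h_2)\sim X(h',h_2)$.
\end{lem}

\begin{proof}
The class $h'-h$ is not effective, since its degree with respect to $h'$ is negative.
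The class $2h-h'$ has degree $2$ with respect to $h$ and square $-4$.
If it were effective, it would be the sum of two disjoint lines $l_1,l_2$.
The elliptic pencil $|h-l_1|$ would then have degree $2$ with respect to the very ample class $h'$, which is impossible.
Riemann--Roch and duality now give $H^1(2h-h')=H^2(h-h')=0$.

Thus $3h-h'$ is $0$-regular with respect to $h$, hence base point free.
A general $\Gamma\in|3h-h'|$ is a smooth curve of genus $3$ and degree $6$.
It lies on no quadric because $2h-\Gamma=h'-h$.
Such a curve is the base locus of a cubo-cubic Cremona transformation: on $\Bl_\Gamma\bP^3$, the system $|3H-E|$ defines a morphism to $\bP^3$ which is the blow-up of a smooth curve $\Gamma'$ (\cite{Ka}, \cite{BL}).
On $D$ this morphism is the embedding by $|h'|$, and its image contains $\Gamma'$ since $D$ is anticanonical.
The class $4h+4h_2-\Gamma=h+h'+4h_2$ is very ample, so Lemma \ref{lem:link} applies.
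\end{proof}

In general $D$ has no such class $h'$, and we create one by specialization.
Let $h_1,h_2$ be vectors of square $4$ in an even lattice, with $h_1\cdot h_2>0$.
Call a vector $v$ \emph{bad} for $(h_1,h_2)$ if
\begin{itemize}
\item $v^2=-2$ and $(v\cdot h_1)(v\cdot h_2)\le0$, or
\item $v^2=0$ and $|v\cdot h_i|\in\{1,2\}$ for some $i$.
\end{itemize}
Suppose that $h_1,h_2\in\Pic D$ and that one of them is ample.
By Saint-Donat's criterion, both are quartic classes if and only if $\Pic D$ contains no bad vector.

\begin{lem}\label{lem:special}
Let $h_1\neq h_2$ be quartic classes on $D$, and let $L$ be the saturation of their span in $\Pic D$.
Let $L'$ be an even lattice of signature $(1,2)$ which contains $L$ primitively and has no bad vector for $(h_1,h_2)$.
Then $(D,h_1,h_2)$ deforms, through K3 surfaces with two quartic classes, to one with Picard lattice $L'$.
\end{lem}

\begin{proof}
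An even lattice of signature $(1,n)$ with $n\le9$ has a primitive embedding in the K3 lattice, unique up to isometry.
So the given embedding of $L$ extends to a primitive embedding of $L'$.
Both components of the period domain of $L^\perp$ contain periods with Picard lattice exactly $L'$.

The bad vectors of the K3 lattice lie outside $L$, so they cut out proper hyperplane sections of this domain.
These form a locally finite family.
Indeed, a bad vector has bounded square, and either it has bounded degree or it is orthogonal to a point of the compact segment $[h_1,h_2]$.
The complement of the hyperplanes in each component is therefore connected.
We conclude by the surjectivity of the period map and the Torelli theorem.
\end{proof}

Let $L_d$ be the lattice with Gram matrix $\left(\begin{smallmatrix}4&d\\d&4\end{smallmatrix}\right)$.

\begin{lem}\label{lem:lattice}
\begin{enumerate}
\item[(i)] For $d\ge6$, the lattice $L_d$ has no bad vector for its basis.
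\item[(ii)] Let $L\subset L'$ be a primitive inclusion of even lattices of signatures $(1,1)$ and $(1,2)$, with $U:=|\det L'/\det L|>2$.
Then no $v\in L'\setminus L$ is bad for a pair of vectors in $L$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $v=xh_1+yh_2$ and $n_i=v\cdot h_i$.
Then
\[
4v^2=n_1^2-(d^2-16)y^2=n_2^2-(d^2-16)x^2.
\]
As $d^2-16\ge20$ is not a square, there is no non-zero isotropic vector, and $v^2=-2$ implies $n_1n_2\neq0$.
Suppose that $v^2=-2$ and $n_1n_2<0$.
Since $xy<0$, the integers $xn_1$ and $yn_2$ have the same sign.
Their sum is $-2$, so both are $-1$.
Then $v=\pm(h_1-h_2)$ and $d=5$, a contradiction.

(ii) Write $v=c+ku$, where $c\in L\otimes\bQ$, $u\perp L$, $u^2=-U$ and $0\neq k\in\bZ$.
We have $c^2=v^2+k^2U$.
If $v^2=-2$, then $c^2>0$, so $v$ has constant non-zero sign on the positive cone of $L$.
If $v^2=0$, then $|v\cdot h_i|\ge2\sqrt U>2$ by the Hodge index inequality.
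\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:web}(a)]
By Lemmas \ref{lem:merge} and \ref{lem:base}, it suffices to connect $X(h_1,h_2)$ to a class with $h_1=h_2$.
Assume that $h_1\neq h_2$, and let $L$ be the saturation of their span.
We may deform $(D,h_1,h_2)$ freely, by Corollary \ref{cor:def}(i).

\smallskip
\noindent\textbf{Step 1.}
We reduce to the case where $h_1,h_2$ is a basis of $L$.

The vector $h_1$ is primitive, so there is $e\in L^*$ with $e\cdot h_1=6$.
Write $e=\frac32h_1+\xi$ with $\xi\perp h_1$.
We may change $e$ by the group $L^*\cap h_1^\perp$, whose generator has square $4/\det L$.
So we can arrange that $-\xi^2\le1/|\det L|$.
The unimodular hyperbolic plane contains an isotropic vector of degree $1$ with respect to any vector of square $4$.
Hence $|\det L|>1$ and $-\xi^2<1$.

Put $L'=L\oplus\bZ h'$ as a group, with $(h')^2=4$ and $h'\cdot v=e\cdot v$ for $v\in L$.
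Then $h'=e+u$ with $u\perp L$ and
\[
U:=-u^2=e^2-4=5+\xi^2>4.
\]
By Lemmas \ref{lem:lattice}(ii) and \ref{lem:special}, we may assume that $\Pic D=L'$.

\begin{claim}
$L'$ has no bad vector for $(h_1,h')$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $v\neq0$ satisfy $v^2\in\{-2,0\}$, with the sign chosen so that $n:=v\cdot h_1>0$.
If $v\in L$, the Cauchy--Schwarz inequality in $h_1^\perp$ gives
\[
v\cdot h'>\tfrac32n-\sqrt{n^2/4-v^2}.
\]
So $v\cdot h'>0$ if $v^2=-2$, and $v\cdot h'>n\ge3$ if $v^2=0$.

If $v=c+ku$ with $k\neq0$, the Hodge index inequality for $c$ and $e$ gives
\[
v\cdot h'\ge\sqrt{(k^2U+v^2)(U+4)}-kU.
\]
For $v^2=-2$ this is positive, because $4k^2U-2U-8>0$.
For $v^2=0$ it exceeds $\frac32|k|$, and it exceeds $2U$ if $k<0$.
Thus a bad vector must have $v^2=0$, $k=1$ and $v\cdot h'=2$.
Then $h'-v\in L$ is isotropic of degree $2$ with respect to $h'$, which we have already excluded.
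\end{proof}

Thus $h'$ is a quartic class, and $X(h_1,h_2)\sim X(h',h_2)$ by Lemma \ref{lem:cremona}.
The pair $h',h_2$ is part of a basis of $L'$, so it spans a primitive sublattice.

\smallskip
\noindent\textbf{Step 2.}
Now let $L=L_d$ with basis $h_1,h_2$.
We have $d\ge5$ by the Hodge index theorem, and $d\neq5$ since otherwise $h_1-h_2$ would be bad.

Suppose that $d\ge7$.
Define $L'=L\oplus\bZ h'$ by
\[
(h')^2=4,\qquad h'\cdot h_1=6,\qquad h'\cdot h_2=d-1.
\]
Then
\[
\det L'=4(d^2-d-21)>2(d^2-16)=2|\det L_d|>2|\det L_{d-1}|.
\]
So $L'$ has signature $(1,2)$.
Apply Lemma \ref{lem:lattice} to the sublattices $\langle h_1,h_2\rangle=L_d$ and $\langle h',h_2\rangle=L_{d-1}$.
It shows that $L'$ has no bad vector for $(h_1,h_2)$ or for $(h',h_2)$.
By Lemmas \ref{lem:special} and \ref{lem:cremona}, we can replace $d$ by $d-1$.

We arrive at $d=6$, where Lemma \ref{lem:cremona} with $h'=h_2$ gives $X(h_1,h_2)\sim X(h_2,h_2)$.
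\end{proof}

\subsection{Prescribing the topology}

Put $B(\lambda):=(\lambda^3-\lambda)/6$.

\begin{lem}\label{lem:poly}
Let $F$ be a finitely generated free abelian group.
Every odd integer valued polynomial of degree at most $3$ on $F^*$ is an integral combination of the polynomials $\lambda$ and $B(\lambda)$ with $\lambda\in F$.
\end{lem}

\begin{proof}
Let $y_1,\ldots,y_n$ be a basis of $F$.
The polynomial is an integral combination of products of binomial coefficients in the $y_i$.
So its cubic part is an integral combination of $y_i^3/6$, $y_i^2y_j/2$ and $y_iy_jy_k$, with distinct indices.
The coefficients of $y_i^2y_j/2$ and $y_iy_j^2/2$ have the same parity, because there is no term $y_iy_j$.
Such cubic forms are generated by the cubic parts of $B(y_i)$, $B(y_i\pm y_j)$ and $B(y_i+y_j+y_k)$.
What remains is an integral linear form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
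Let $G=H_2(M)$, and choose a surjection $F=\bZ^n\to G$.
By Lemma \ref{lem:bordism}, the class of $M$ lifts to $\Omega_6(F)$.
Let $\chi$ be the polynomial of such a lift.

\smallskip
\noindent\textbf{Step 1: the gluing.}
Let $D$ be a K3 surface with Picard lattice $L_9$ and basis $e_1,e_2$ in the positive cone.
The identity
\[
4(xe_1+ye_2)^2=(4x+9y)^2-65y^2
\]
shows that $L_9$ has no non-zero isotropic vector.
Reducing it modulo $5$ shows that there is no vector of square $-2$.
So every class in the positive cone is ample and base point free, and it is a quartic class if its square is $4$.

By Pell's equation, there is $g\in SO(L_9)$ of infinite order preserving the positive cone.
For $\nu\ge1$, put $h_1=g^\nu e_1$, $h_2=g^{-\nu}e_1$, and let $c=c_\nu$ be the trace of $g^\nu$.
Embed $D$ in $Y_i=\bP^3$ by $|h_i|$.
Since $g^\nu+g^{-\nu}$ is the scalar $c$, we have
\[
N_1+N_2=4c\,e_1.
\]
Here $c_\nu\to\infty$, and $c_{\nu+1}/c_\nu$ is bounded.

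We shall choose a list $(A_1,\lambda_1),\ldots,(A_r,\lambda_r)$ of ample classes $A_i$ with \emph{labels} $\lambda_i\in F$, such that
\begin{equation}\label{eq:balance}
\sum_{i=1}^rA_i\otimes\lambda_i=0\quad\text{in }\Pic D\otimes F.
\end{equation}
For large $\nu$, the class $A_{r+1}:=4ce_1-\sum_{i\le r}A_i$ is ample.
Let
\[
X=X(\bP^3,\bP^3;C_1,\ldots,C_{r+1}),\qquad C_i\in|A_i|.
\]
Let $E_i$ be the pull-back to $X_1$ of the $i$-th exceptional divisor.
By \eqref{eq:balance}, each $\eta\in F^*$ defines a line bundle $L_\eta=(\sum\lambda_i(\eta)E_i,\,0)$ on $X$.
Dually, we obtain a homomorphism $H_2(X)\to F$.

\smallskip
\noindent\textbf{Step 2: the polynomial $\chi$.}
A \emph{block} is a list of one of the forms
\begin{align*}
[A,A';\lambda]&:=\bigl((A,\lambda),(A',0),(A,-\lambda)\bigr),\\
[A,0;\lambda]&:=\bigl((A,\lambda),(A,-\lambda)\bigr).
\end{align*}
Our list will be a concatenation of blocks followed by terms with label $0$, so \eqref{eq:balance} will hold.

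\begin{claim}\label{claim:block}
The polynomial $\eta\mapsto\chi(X,L_\eta)$ is the sum over the blocks of
\[
-(4A^2+A\cdot A')\,B(\lambda)-\tfrac12A^2\,\lambda .
\]
\end{claim}

\begin{proof}[Proof of Claim]
Let $L=\sum\lambda_i(\eta)E_i$.
It is trivial on $D\in|{-K_{X_1}}|$.
So Lemma \ref{lem:top}(iii) and Riemann--Roch give $\chi(X,L_\eta)=L^3/6+c_2(X_1)\cdot L/12$.

Consider one blow-up along a curve $C\subset D$, and let $N$ be the normal bundle of $D$ before the blow-up.
For a divisor class $P$ and $P'=P+xE$, we have
\begin{align*}
(P')^3&=P^3-3x^2\,P\cdot C-x^3(N\cdot C+C^2),\\
c_2\cdot P'&=c_2\cdot P+P\cdot C+x\,N\cdot C.
\end{align*}
At the start of each block, the partial sum $P$ of $L$ is trivial on $D$.
Put $x=\lambda(\eta)$, $a=A^2$, $p=A\cdot A'$ and $q=N\cdot A$, with $N$ taken at the start of the block.
The block changes the cube by
\[
-x^3(q+a)-3ax^3+x^3(q-p)=-(4a+p)x^3.
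\]
It changes the product with $c_2$ by
\[
xq+xp+xa-x(q-a-p)=2(a+p)x.
\]
Its contribution is therefore $-(4a+p)B(x)-ax/2$.
The final terms with label $0$ and the curve $C_{r+1}$ contribute nothing.
\end{proof}

Take $A\in\{2e_1,e_1+e_2\}$ and $A'\in\{2e_1,3e_1\}$.
The pairs $(4A^2+A\cdot A',\,A^2/2)$ are
\[
(80,8),\quad(88,8),\quad(130,13),\quad(143,13),
\]
and they generate $\bZ^2$.
Replacing $\lambda$ by $-\lambda$ reverses the sign of a contribution.
By Lemma \ref{lem:poly}, we can therefore choose finitely many blocks of these four types whose total contribution is $\chi$.
We call them the \emph{main blocks}.
By adding blocks with $\lambda=0$, we make all four types occur, so that the $A_i$ generate $\Pic D$.

\smallskip
\noindent\textbf{Step 3: a presentation of $G$.}
Choose $\mu_1,\ldots,\mu_s\in F$ with the following properties.
The first $n$ terms form a basis.
Each later term $\mu_j$ is $-\mu_a$ or $-\mu_a-\mu_b$ with $a,b<j$.
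The sequence contains the element $\lambda$ of every main block and a generating set of $\Ker(F\to G)$.

For each $j$, append the blocks $[Te_1,0;\mu_j]$ and $[Te_1,0;-\mu_j]$, where $T>0$ will be fixed in Step 4.
Their contributions cancel.
Let $i(j)$ and $i'(j)$ be the indices of the two terms of the first of these blocks.
Their labels are $\mu_j$ and $-\mu_j$.

Consider generators $\alpha,x_1,\ldots,x_r$.
For a multiset $I$ of at most three indices, the \emph{relation $I$} is $\alpha+\sum_{i\in I}x_i=0$.
We impose the following relations.
\begin{enumerate}
\item $I=\emptyset$.
\item For $j>n$, the relation $\{i(j),i(a)\}$ or $\{i(j),i(a),i(b)\}$ which expresses the definition of $\mu_j$.
\item For each $j$, the relation $\{i'(j),i(j)\}$.
\item For every remaining index $i$, exactly one relation, namely $\{i\}$ with $\lambda_i=0$, or $\{i,i(j)\}$ with $\lambda_i=-\mu_j$, or $\{i,i'(j)\}$ with $\lambda_i=\mu_j$.
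\item $\{i(j)\}$ for each $\mu_j$ in the chosen generating set of $\Ker(F\to G)$.
\end{enumerate}
Relations (1)--(4) successively eliminate all generators except $x_{i(1)},\ldots,x_{i(n)}$.
Hence $\alpha\mapsto0$, $x_i\mapsto\lambda_i$ identifies the group presented by (1)--(5) with $G$.

\smallskip
\noindent\textbf{Step 4: realizing the relations by lines.}
For each relation $I$, take two lines in $Y_1=\bP^3$.
We choose all these lines pairwise disjoint and transverse to $D$.
Assign the four points in which such a line meets $D$ to the indices in $I$, counted with multiplicity, and assign the points left over to $r+1$.

Each index of a main block receives two points, and its class is a sum of at least two very ample classes.
Take $T$ larger than the total number of points, and then take $\nu$ large.
Then each $A_i$ is the sum of a base point free class (possibly zero) and of one very ample class for each point assigned to $i$.

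Consider sums of hyperplane sections, one through each assigned point.
They show that the members of $|A_i|$ through these points have no other base point.
They also show that a general member is smooth at these points, with general tangent directions there.
By Bertini's theorem, we can choose smooth connected curves $C_i\in|A_i|$ such that $\sum C_i$ has only nodes and $C_i$ meets the lines exactly in its assigned points.
By Theorem \ref{thm:web}(a), the 3-fold $X$ is connected to the quintic.

Let $\ell\subset X_1$ be the strict transform of one of the lines.
It is disjoint from $D$.
Its normal bundle is the subsheaf of $\cO(1)^{\oplus2}$ of sections whose values at the four points lie in the tangent directions of the corresponding curves.
This subsheaf has degree $-2$.
It has no sections if two of the directions equal the first summand and two equal the second, so it has none for general directions.
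Thus the lines give disjoint $(-1,-1)$-curves $\ell_1,\ldots,\ell_m\subset X_0\setminus D$.

\begin{claim}\label{claim:H2}
The composition $H_2(X)\to F\to G$ induces an isomorphism $H_2(X)/\langle\ell_1,\ldots,\ell_m\rangle\simeq G$.
\end{claim}

\begin{proof}[Proof of Claim]
Modulo $(D,-D)$, every class in $\Ker\rho$ has a unique representative without $E_{r+1}$.
So $H^2(X,\bZ)$ consists of the classes $(\alpha H+\sum_{i\le r}x_iE_i,\ \beta H)$ with
\begin{equation}\label{eq:match}
\alpha h_1+\sum_{i\le r}x_iA_i=\beta h_2,
\end{equation}
where $H$ denotes the hyperplane classes.
The $A_i$ generate $\Pic D$, which is primitive in $H^2(D,\bZ)$.
By Lemma \ref{lem:top}(ii), $H_2(X)$ is the dual of $H^2(X,\bZ)$.
It therefore has generators $\alpha,x_1,\ldots,x_r,\beta$, subject to the two coordinates of \eqref{eq:match}.

A line attached to $I$ has class $\alpha+\sum_{i\in I}x_i$.
By Step 3, these classes reduce the free group on the generators to $G\oplus\bZ\beta$.
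By \eqref{eq:balance}, equation \eqref{eq:match} then reads $\beta h_2=0$.
As $h_2$ is primitive, this is equivalent to $\beta=0$.
\end{proof}

\smallskip
\noindent\textbf{Step 5: smoothing.}
Contract $\ell_1,\ldots,\ell_m$, and let $S$ be as in Proposition \ref{prop:smooth}.
Each $\ell_j$ has the same class as another of these curves.
So there is a vector $v$ tangent to $\{t=0\}$ with $d\epsilon_j(v)\neq0$ for all $j$.
Choose coordinates on $S$ which include $t$, and consider the arc $\sigma(\tau)+\tau^2v$ with $\sigma$ as in \eqref{eq:arc}.
Along it $t=\tau$, and each $\epsilon_j$ is $\tau^2$ times a unit.
Its fiber $X'$ over a small $\tau\neq0$ is smooth, with trivial canonical bundle.
By Corollary \ref{cor:def}(ii), $X'$ is connected to $X$, hence to the quintic.

The total space of this family has an ordinary double point at each node.
Blowing up these points gives a semistable family.
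The components of its central fiber are $Y_2$, the blow-up of $X_1$ along the $\ell_j$, and $m$ smooth quadric 3-folds.
They are projective and rational.
The double locus is the disjoint union of $D$ and $m$ quadric surfaces.
The hyperplane classes of $Y_2$ and of the quadric 3-folds restrict to a positive definite subspace of dimension $m+1$.
By Theorem \ref{thm:sano}, $H^3(X')$ is pure and polarized.

As in Lemma \ref{lem:top}, the Hodge spectral sequence of $X'$ degenerates, $H^1(X')=0$, and $H^2(X')$ is of type $(1,1)$.
Duality takes care of $H^4$ and $H^5$.
Hence $X'$ satisfies the $\partial\bar\partial$-lemma (see \cite[Remark 2.3]{Sa}).

Topologically, $X'$ is obtained from $X$ by surgery on the $2$-spheres $\ell_j$ \cite{Cl}.
So it is simply connected, and $H_2(X')=G$ by Claim \ref{claim:H2}.
The trace of the surgery is a spin bordism over $K(G,2)$.
By Step 2 and Theorem \ref{thm:class}(i), the class of $X$ in $\Omega_6(F)$ is the chosen lift of that of $M$.
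Therefore $X'$ and $M$ have the same class in $\Omega_6(G)$.
By Theorem \ref{thm:class}(ii),
\[
X'\cong M\#k(S^3\times S^3)\quad\text{whenever}\quad b_3(X')=b_3(M)+2k,\ k\ge0.
\]

\smallskip
\noindent\textbf{Step 6: the value of $k$.}
It remains to show that $b_3(X')/2$ can be any sufficiently large integer.
We have $b_2(X)=r$, so the classes $\ell_j$ span a subgroup of rank $r-\rk G$.
Each surgery lowers the Euler number by $2$.
With Lemma \ref{lem:top}(ii), this gives
\begin{equation}\label{eq:b3}
\tfrac12b_3(X')=20+\sum_{i=1}^{r+1}\bigl(\tfrac12A_i^2+1\bigr)+m-r+\rk G.
\end{equation}

Put $p=\lfloor c^{4/5}\rfloor$ and $q=\lfloor c^{1/2}\rfloor$.
Append to the list $z$ terms $(qe_1,0)$, where $0\le z\le(4c-9p)/q$.
Append also eight terms $((p\pm j_l)e_1,0)$, where $l=1,\ldots,4$ and $0\le j_l\le p/2$.
Give each new index $i$ the relation $\{i\}$, and allow up to three additional lines for the relation $\emptyset$.
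The class $A_{r+1}$ now differs by a fixed class from a multiple of $e_1$ with coefficient at least $p$, and it receives $O(c^{1/2})$ points.
So Steps 4 and 5 apply to all these choices once $\nu$ is large.

Let $\varphi(z)$ be the value of \eqref{eq:b3} when all $j_l$ vanish and there are no additional lines.
For large $c$ we have
\[
\varphi(0)\ge c^2,\qquad\varphi(z_{\max})=O(c^{8/5}),\qquad|\varphi(z+1)-\varphi(z)|=O(c^{3/2}).
\]
The remaining choices add $4\sum j_l^2+\delta$ with $0\le\delta\le3$.
By Lagrange's four square theorem, this can be any integer in $[0,p^2]$.
Since $p^2/c^{3/2}\to\infty$, every integer in $[\varphi(z_{\max}),c^2]$ occurs.
As $c_{\nu+1}/c_\nu$ is bounded, these intervals cover all large integers.
\end{proof}

\section{Examples}

\subsection{Hodge--Riemann line bundles}

Let $X$ be a Calabi--Yau 3-fold which satisfies the $\partial\bar\partial$-lemma and has polarized $H^3$.
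A line bundle $L$ on $X$ is Hodge--Riemann if and only if
\begin{equation}\label{eq:HR}
L^3>0\quad\text{and}\quad(\xi,\xi')\mapsto L\cdot\xi\cdot\xi'\ \text{ has signature }(1,b_2-1).
\end{equation}

\begin{eg}
Suppose that $M$ in Theorem \ref{thm:main} has a class in $H^2(M,\bZ)$ satisfying \eqref{eq:HR}.
Since $\Pic X=H^2(X,\bZ)$, the resulting 3-folds have a Hodge--Riemann line bundle.
This applies to every simply connected projective 3-fold $M$ whose canonical class is divisible by $2$, for instance to the blow-up of $\bP^3$ at any number of points.

At the other extreme, let $M$ be a connected sum of copies of $S^2\times S^4$.
We then obtain $\partial\bar\partial$-manifolds connected to the quintic with arbitrary $b_2$ and identically zero cubic form.
They have no Lefschetz class.
\end{eg}

\begin{proof}[Proof of Corollary \ref{cor:HS}]
The 3-fold $X(a)$ of \cite[Theorem 3.4]{HS} is of the type in Theorem \ref{thm:web}(b).
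The gluing is the $a$-th power of a product of two covering involutions.
The centers are $a$ distinct smooth members of $|f_1|$, followed by a general member of a base point free ample system.
Their sum has only nodes, so $X(a)$ is connected to the quintic.
By \cite[Corollaries 1.5 and 1.7]{Sa}, it satisfies the $\partial\bar\partial$-lemma and has polarized $H^3$.
It remains to find a rational class satisfying \eqref{eq:HR}.

Use the basis of $H^2(X(a),\bQ)$ given in \cite[Example 4.6]{Sa}.
A class is then a pair $(H_1+\sum_{i=1}^ax_iE_i,\ H_2)$, where $H_1=(x,y,z)$ and $H_2=(x',y',z')$ are classes on $(\bP^1)^3$ satisfying
\begin{gather*}
x+\sum x_i=x'+(4a^2-2a)y'+(4a^2+2a)z',\\
y=(1-2a)y'-2az',\qquad z=2ay'+(1+2a)z'.
\end{gather*}
We take as coordinates $x_1,\ldots,x_a$ and
\[
w=\tfrac12(x+x'),\qquad p=y'+z',\qquad q=z'-y'+2ap.
\]
Then $y+z=p$, $z-y=q+2ap$ and $x-x'=2aq-\sum x_i$.
The $E_i$ are disjoint, with $H_1\cdot E_i^2=-2p$ and $E_i^3=-8$.
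By Lemma \ref{lem:top}(iii), the cubic form is
\begin{align*}
\Phi&=6xyz+6x'y'z'-\sum(6px_i^2+8x_i^3)\\
&=-3w\bigl((4a^2-1)p^2+q^2\bigr)-12a^2pq^2+6apq\sum x_i-\sum(6px_i^2+8x_i^3).
\end{align*}

Let $L$ be the class with $w=-2a^2$, $p=1$, $q=0$ and $x_1=\cdots=x_a=a$.
Then
\[
L^3=16a^4-6a^3-6a^2>0.
\]
The form in \eqref{eq:HR} is one sixth of the Hessian of $\Phi$ at $L$.
The only non-zero entry in the row of $w$ is $\Phi_{wp}=-6(4a^2-1)$.
So the Hessian is the sum of a hyperbolic plane and of its restriction to the variables $q,x_1,\ldots,x_a$.
The non-zero entries of this restriction are
\[
\Phi_{qq}=-12a^2,\qquad\Phi_{qx_i}=6a,\qquad\Phi_{x_ix_i}=-12-48a.
\]
It is negative definite, because $a(6a)^2<12a^2(12+48a)$.
The signature is therefore $(1,a+2)$, and a positive integral multiple of $L$ is a Hodge--Riemann line bundle.
\end{proof}

\begin{thebibliography}{CHNP}

\bibitem[Ag]{Ag} R.~Aguilar, \emph{Log conifold transitions}, arXiv:2606.31072.

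\bibitem[BL]{BL} J.~Blanc and S.~Lamy, \emph{Weak Fano threefolds obtained by blowing-up a space curve and construction of Sarkisov links}, Proc. Lond. Math. Soc. \textbf{105} (2012).

\bibitem[Ch]{Ch} K.-W.~Chen, \emph{On the Hodge structures of global smoothings of normal crossing varieties}, arXiv preprint, 2024.

\bibitem[Cl]{Cl} H.~Clemens, \emph{Double solids}, Adv. Math. \textbf{47} (1983).

\bibitem[CHNP]{CHNP} A.~Corti, M.~Haskins, J.~Nordstr\"om and T.~Pacini, \emph{Asymptotically cylindrical Calabi--Yau 3-folds from weak Fano 3-folds}, Geom. Topol. \textbf{17} (2013).

\bibitem[EM]{EM} S.~Eilenberg and S.~MacLane, \emph{On the groups $H(\Pi,n)$, II}, Ann. of Math. \textbf{60} (1954).

\bibitem[FP]{FP} J.~Fine and D.~Panov, \emph{Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle}, Geom. Topol. \textbf{14} (2010).

\bibitem[Fr86]{Fr86} R.~Friedman, \emph{Simultaneous resolution of threefold double points}, Math. Ann. \textbf{274} (1986).

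\bibitem[Fr91]{Fr91} R.~Friedman, \emph{On threefolds with trivial canonical bundle}, Proc. Sympos. Pure Math. \textbf{53} (1991).

\bibitem[Fr19]{Fr19} R.~Friedman, \emph{The $\partial\bar\partial$-lemma for general Clemens manifolds}, Pure Appl. Math. Q. \textbf{15} (2019).

\bibitem[GH]{GH} P.~Green and T.~H\"ubsch, \emph{Connecting moduli spaces of Calabi--Yau threefolds}, Comm. Math. Phys. \textbf{119} (1988).

\bibitem[HS]{HS} K.~Hashimoto and T.~Sano, \emph{Examples of non-K\"ahler Calabi--Yau 3-folds with arbitrarily large $b_2$}, Geom. Topol. \textbf{27} (2023).

\bibitem[Hu]{Hu} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[Ka]{Ka} S.~Katz, \emph{The cubo-cubic transformation of $\bP^3$ is very special}, Math. Z. \textbf{195} (1987).

\bibitem[KN]{KN} Y.~Kawamata and Y.~Namikawa, \emph{Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi--Yau varieties}, Invent. Math. \textbf{118} (1994).

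\bibitem[Kr]{Kr} M.~Kreck, \emph{Surgery and duality}, Ann. of Math. \textbf{149} (1999).

\bibitem[Lee]{Lee} N.-H.~Lee, \emph{Calabi--Yau construction by smoothing normal crossing varieties}, Internat. J. Math. \textbf{21} (2010).

\bibitem[Li]{Li} C.~Li, \emph{Polarized Hodge structures for Clemens manifolds}, Math. Ann. \textbf{389} (2024).

\bibitem[LT]{LT} P.~Lu and G.~Tian, \emph{The complex structures on connected sums of $S^3\times S^3$}, Manifolds and geometry (Pisa, 1993), Cambridge University Press, 1996.

\bibitem[Na]{Na} Y.~Namikawa, \emph{On deformations of Calabi--Yau 3-folds with terminal singularities}, Topology \textbf{33} (1994).

\bibitem[Og]{Og} K.~Oguiso, \emph{Isomorphic quartic K3 surfaces in the view of Cremona and projective transformations}, Taiwanese J. Math. \textbf{21} (2017).

\bibitem[Re]{Re} M.~Reid, \emph{The moduli space of 3-folds with $K=0$ may nevertheless be irreducible}, Math. Ann. \textbf{278} (1987).

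\bibitem[Sa]{Sa} T.~Sano, \emph{On Hodge structures of compact complex manifolds with semistable degenerations}, arXiv preprint, 2024.

\bibitem[Te]{Te} P.~Teichner, \emph{On the signature of four-manifolds with universal covering spin}, Math. Ann. \textbf{295} (1993).

\bibitem[Wal]{Wal} C.~T.~C.~Wall, \emph{Classification problems in differential topology. V. On certain 6-manifolds}, Invent. Math. \textbf{1} (1966).

\bibitem[Wan]{Wan} S.-S.~Wang, \emph{On the connectedness of the standard web of Calabi--Yau 3-folds and small transitions}, Asian J. Math. \textbf{22} (2018), arXiv:1603.03929.

\end{thebibliography}

\end{document}
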